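\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\mathbb R^{n+1}}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bel}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Single layer potentials and the square Dini condition]{Gradients of single layer potentials and uniform rectifiability: the sharp square Dini condition}
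\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_A=-\dv A\nabla$ be a uniformly elliptic operator in $\Rn$, $n\ge2$, with real and possibly non-symmetric coefficients, and let $T_\mu$ be the gradient of its single layer potential. We find all the moduli of continuity $\theta$ of $A$ for which the codimension one David--Semmes theorem holds for $T_\mu$. They are those with
\[
\int_0^1\theta(t)^2\,\frac{dt}t<\infty .
\]
In this range the kernel of $T_\mu$ need not be of Calder\'on--Zygmund type. For compactly supported $n$-Ahlfors--David regular measures $\mu$ we prove the following.
\begin{enumerate}
\item For square Dini coefficients, $T_\mu$ is bounded on $L^2(\mu)$ exactly when $\mu$ is uniformly rectifiable. If $\supp\mu$ is purely unrectifiable, it is removable for Lipschitz solutions.
\item Both implications, and the removability statement, fail for every other modulus. The rectifiability of absolutely continuous elliptic measure also fails for every such modulus.
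\item If $A$ is continuous and satisfies a Dahlberg--Kenig--Pipher type condition with an arbitrary constant, then the $L^2(\mu)$-boundedness of the maximal operator associated with $T_\mu$ implies uniform rectifiability.
\item For discontinuous coefficients, $T_\mu$ may be bounded on a purely unrectifiable set even when the Dahlberg--Kenig--Pipher constant vanishes at small scales.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how rough the coefficients of an elliptic operator may be if its single layer potential is still to detect uniform rectifiability.

A Radon measure $\mu$ in $\Rn$ has \emph{$n$-growth} if $\mu(B(x,r))\le Cr^n$ for all balls. It is \emph{AD-regular} if also $\mu(B(x,r))\ge C^{-1}r^n$ for $x\in\supp\mu$ and $0<r<\diam(\supp\mu)$. It is \emph{uniformly rectifiable} (UR) if moreover, for some $M$ and all such $x,r$, there is an $M$-Lipschitz image $G$ of a ball of radius $r$ in $\R^n$ with $\mu(G\cap B(x,r))\ge r^n/M$. A closed set $E$ is AD-regular or UR when $\HH^n|_E$ is. Rectifiability always refers to dimension $n$, except for subsets of the plane.

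David and Semmes \cite{DS91} showed that an AD-regular measure is UR if and only if all singular integrals with smooth odd kernels are bounded on $L^2(\mu)$, and they asked whether the Riesz transform alone is enough. Mattila, Melnikov and Verdera \cite{MMV96} proved this in the plane, and Nazarov, Tolsa and Volberg \cite{NTV14a} in codimension one. A solution in higher codimension has been announced in \cite{Op26}. The codimension one theorem led to the description of the removable sets of finite measure for Lipschitz harmonic functions \cite{NTV14b}, and to the rectifiability of absolutely continuous harmonic measure \cite{AHM16}.

\medskip
Let $n\ge2$ and let $A$ be a real measurable matrix in $\Rn$ which is \emph{uniformly elliptic}:
\[
\langle A(x)\xi,\xi\rangle\ge\Lambda^{-1}|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi| .
\]
Let $\Gamma_A$ be the fundamental solution of $L_A=-\dv A\nabla$ (see \cite{HK07}) and put $S_A\nu(x)=\int\Gamma_A(x,y)\,d\nu(y)$. The counterpart of the Riesz transform is $T_\mu f=\nabla S_A(f\mu)$. For the coefficients studied here, $\nabla_x\Gamma_A$ need not be defined on $\supp\mu$. We therefore truncate by averaging, and set
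\[
T_{\mu,t}f(x)=\fint_{B(x,t)}\nabla S_A(f\mu)(z)\,dz,\qquad T_{\mu,*}f=\sup_{t>0}|T_{\mu,t}f| .
\]
We say that $T_\mu$ is \emph{bounded on $L^2(\mu)$} if the operators $T_{\mu,t}$ are bounded uniformly in $t$. For the coefficients considered in \cite{CMT19,PPT21,MMPT23}, the operator $T_{\mu,t}$ differs from the usual truncation by a maximal function, so this is the usual notion.

For H\"older continuous $A$ and compactly supported AD-regular $\mu$, the operator $T_\mu$ is bounded if and only if $\mu$ is UR. This is due to Conde-Alonso, Mourgoglou and Tolsa \cite{CMT19} and to Prat, Puliatti and Tolsa \cite{PPT21}. Molero, Mourgoglou, Puliatti and Tolsa \cite{MMPT23}, whose work is our starting point, extended the result to coefficients whose mean oscillation $\omega_A$ satisfies $\int_0^1\omega_A(t)\log\frac1t\,\frac{dt}t<\infty$. They did so by comparing the norms of $T_\mu$ and of the Riesz transform for all compactly supported measures with $n$-growth. Merlo, Mourgoglou and Puliatti \cite{MMP25} then solved free boundary problems for elliptic measure under hypotheses of the same type. All these works rest on pointwise Calder\'on--Zygmund estimates for $\nabla_x\Gamma_A$. Such estimates are lost beyond the Dini class: solutions may have unbounded gradient already for the modulus $1/\log(1/t)$, see \cite{JMV09}.

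Boundary value problems suggest a different threshold. By Fabes, Jerison and Kenig \cite{FJK84}, the sharp condition for the absolute continuity of elliptic measure in a smooth domain is the \emph{square} Dini condition. Its scale invariant relative is the Dahlberg--Kenig--Pipher (DKP) condition \cite{KP01}, under which elliptic measure detects uniform rectifiability in uniform domains \cite{HMMTZ21}.

A \emph{modulus} is a continuous, concave, nondecreasing function $\theta\colon[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. We write $A\in C^\theta$ if $|A(x)-A(y)|\le C\theta(|x-y|)$. A compact set $E$ is \emph{removable for Lipschitz solutions} if, for every open set $U$, each Lipschitz function on $U$ which solves $L_Au=0$ in $U\setminus E$ solves it in $U$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\theta$ be a modulus. The following are equivalent, where $A$ ranges over all uniformly elliptic matrices in $C^\theta$ and $\mu$ over all compactly supported AD-regular measures in $\Rn$.
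\begin{enumerate}
\item[(a)] $\displaystyle\int_0^1\theta(t)^2\,\frac{dt}t<\infty$.
\item[(b)] Whenever $T_\mu$ is bounded on $L^2(\mu)$, the measure $\mu$ is UR.
\item[(c)] Whenever $\mu$ is UR, the operator $T_\mu$ is bounded on $L^2(\mu)$.
\item[(d)] Whenever $\supp\mu$ is purely unrectifiable, it is removable for Lipschitz solutions of $L_Au=0$.
\end{enumerate}
\end{theorem}

The positive statements hold under weaker hypotheses. Set
\begin{gather*}
\alpha_A(x,t)=\Big(\fint_{B(x,t)}\Big|A-\fint_{B(x,t)}A\Big|^2\Big)^{1/2},\\
\mathcal C_{A,\mu}(r)=\sup_{x\in\supp\mu,\ 0<t\le r}\ \frac1{t^n}\int_{B(x,t)}\int_0^t\alpha_A(y,s)^2\,\frac{ds}s\,d\mu(y).
\end{gather*}
The finiteness of $\mathcal C_{A,\mu}$ is a two-sided form of the weak DKP condition of \cite{DLM22}.

\begin{theorem}\label{thm:DKP}
Let $A$ be uniformly elliptic and continuous, and let $\mu$ be AD-regular with compact support.
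\begin{enumerate}
\item If $\mathcal C_{A,\mu}(1)<\infty$ and $T_{\mu,*}$ is bounded on $L^2(\mu)$, then $\mu$ is UR.
\item If $\mathcal C_{A,\mu}(r)\to0$ as $r\to0$, then the uniform rectifiability of $\mu$, the $L^2(\mu)$-boundedness of $T_\mu$ and the $L^2(\mu)$-boundedness of $T_{\mu,*}$ are equivalent.
\end{enumerate}
\end{theorem}

Part (2) applies to every $\mu$ when $A$ is square Dini continuous. It also covers the coefficients of \cite{MMPT23}, which have continuous representatives and satisfy $\alpha_A(x,t)^2\lesssim\omega_A(t)$.

There is a pointwise version as well, in which a single solution takes the place of the operator. It involves the condition
\begin{equation}\label{eq:pt}
\int_0^1\alpha_A(x,t)^2\,\frac{dt}t<\infty .
\end{equation}

\begin{theorem}\label{thm:pt}
Let $A$ be uniformly elliptic and continuous, and let $\mu$ be AD-regular with compact support $E$. Let $u\in W^{1,2}_{\rm loc}(U)$ solve $L_Au=f\mu$ in an open set $U$, with $f\in L^2(\mu)$. Then for $\mu$-a.e.\ $x\in U$ at which $f(x)\ne0$ and \eqref{eq:pt} holds,
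\[
\limsup_{t\to0}\Big|\fint_{B(x,t)}\nabla u\Big|<\infty\quad\Longleftrightarrow\quad x\text{ belongs to the rectifiable part of }E.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $A$ be uniformly elliptic and continuous. Let $E$ be compact with $\HH^n(E)<\infty$, and assume \eqref{eq:pt} at $\HH^n$-a.e.\ $x\in E$.
\begin{enumerate}
\item If $E$ is AD-regular and purely unrectifiable, then it is removable for Lipschitz solutions.
\item If $\mu=\HH^n|_E$ has positive lower $n$-density $\mu$-a.e.\ and $T_{\mu,*}$ is bounded on $L^2(\mu)$, then $E$ is rectifiable.
\end{enumerate}
\end{corollary}

Unlike \cite{MMPT23}, we make no assertion about measures with vanishing lower density. The sharpness of our hypotheses is shown by three examples.

\begin{theorem}\label{thm:ex}
Let $n\ge2$ and let $\theta$ be a modulus. The matrices below are symmetric and uniformly elliptic.
\begin{enumerate}
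\item If $\int_0^1\theta^2\,\frac{dt}t=\infty$, there are $A\in C^\theta$ and a cube $E$ in a hyperplane such that $T_\mu$ is unbounded on $L^2(\mu)$ for $\mu=\HH^n|_E$.
\item If $\int_0^1\theta^2\,\frac{dt}t=\infty$, there are $A\in C^\theta$ and a compact, AD-regular, purely unrectifiable set $E$ such that $T_\mu$ is bounded on $L^2(\mu)$ for $\mu=\HH^n|_E$. The set $E$ is not removable for Lipschitz solutions. It lies in the boundary of a bounded domain whose elliptic measure $\omega$ satisfies $0\ne\omega|_E\ll\HH^n|_E$.
\item If $\int_0^1\theta\,\frac{dt}t=\infty$, there are $A$ with $\sup_x\alpha_A(x,t)\lesssim\theta(t)$ and a compact, AD-regular, purely unrectifiable set $E$ such that $T_\mu$ is bounded on $L^2(\mu)$ for $\mu=\HH^n|_E$.
\end{enumerate}
\end{theorem}

If $\theta(t)=1/\log(1/t)$ for small $t$, the example in (3) has $\mathcal C_{A,\mu}(r)\to0$. So continuity cannot be omitted from Theorem \ref{thm:DKP}(2), and the David--Semmes theorem is false under the weak DKP condition alone.

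David and Mayboroda \cite{DM21} first constructed an elliptic measure which is absolutely continuous on a purely unrectifiable set, using a self-similar scalar coefficient. Part (2) shows that this can occur for uniformly continuous coefficients. In uniform domains with AD-regular boundary, continuous coefficients do force rectifiability when $\HH^n\ll\omega$ on the boundary \cite{AM19,TZ21}.

\medskip
The proof of the positive results uses no kernel estimates for $L_A$. It has three steps.
\begin{enumerate}
\item Near a UR set we measure vector fields by the sum of a nontangential maximal function and a square function. We show that the Helmholtz projection is bounded in this norm, by splitting any field explicitly into a gradient, a divergence free field and a square summable error. This is a version for UR sets of the integration by parts behind Dahlberg's bilinear estimate \cite{Dah86}. The error plays the role of the perturbations in \cite{FKP91}.
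\item It follows that, on a set with UR constants $M$, the operator $T_\mu$ differs from a Riesz transform by at most $C(M)\ve$, where $\ve$ measures the oscillation of $A$.
\item For the converse no bound on $M$ is available, so we induct on the scale. If the Riesz transform satisfies a testing condition down to scale $2\rho$, then by \cite{NTV14a} an approximation of $\mu$ at scale $\rho$ is UR. By the second step the testing condition then holds down to scale $\rho$, \emph{with the same constant}. This replaces the absorption argument of \cite{MMPT23}.
\end{enumerate}
The examples use planar quasiconformal maps, following Carleson \cite{Ca67} and Caffarelli, Fabes and Kenig \cite{CFK81}. The maps in (1) and (2) are built from Kuiper's corrugations \cite{Ku55}. A corrugation of amplitude $\ve$ changes lengths by about $\ve^2/4$, which explains the exponent $2$.

\subsection*{Structure of the paper}
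Section \ref{sec:prel} lists the known results that we use. Section \ref{sec:helm} contains the estimate for the Helmholtz projection, and Section \ref{sec:main} the resulting comparison with constant coefficients. In Section \ref{sec:approx} we introduce the approximating measures and carry out the induction. Theorems \ref{thm:DKP} and \ref{thm:pt} are proved in Section \ref{sec:proofs}. Section \ref{sec:ex} contains the examples and the proof of Theorem \ref{thm:main}.

\section{Preliminaries and notation}\label{sec:prel}

\subsection*{General notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The side length of a cube $Q$ is $\ell(Q)$, and $\lambda Q$, $\lambda B$ are concentric dilates. The Hardy--Littlewood maximal operator of a measure $\sigma$ is $M_\sigma$, and $M_n\nu(x)=\sup_t t^{-n}|\nu|(B(x,t))$. An integral over a range of scales $\int_a^b$ with $a>b$ is understood to be zero. The UR constants of a measure include its AD-regularity constant.

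\subsection*{Potentials}
If $\mu$ has $n$-growth in $\Rn$, $n\ge1$, then for every cube $Q$ we have the trace inequality (see \cite{Ma11})
\begin{equation}\label{eq:trace}
\int_Q\Big|\varphi-\fint_Q\varphi\,dx\Big|^2d\mu\lesssim\ell(Q)\int_Q|\nabla\varphi|^2dx .
\end{equation}
Let $n\geq2$, and let $f\in L^2(\mu)$ be supported in a ball of radius $r$. By \eqref{eq:trace} and Sobolev's inequality, $S_A(f\mu)$ is the finite energy solution of $L_Au=f\mu$, and
\begin{equation}\label{eq:energy}
\|\nabla S_A(f\mu)\|_{L^2(\Rn)}^2\lesssim r\|f\|^2_{L^2(\mu)} .
\end{equation}

Throughout, $A_0$ is a constant matrix with ellipticity constant $\Lambda$. We write $S_0=S_{A_0}$ and
\[
\RR_t\nu(x)=\int_{|x-y|>t}\nabla_x\Gamma_{A_0}(x,y)\,d\nu(y),\qquad\RR_*\nu=\sup_t|\RR_t\nu| .
\]
Up to a linear change of variables, this kernel is the Riesz kernel. Its size and smoothness give
\begin{equation}\label{eq:avg}
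\Big|\RR_t\nu(x)-\fint_{B(x,t)}\nabla S_0\nu\Big|\lesssim M_n\nu(x).
\end{equation}

\subsection*{Uniform rectifiability}
Let $\sigma$ be AD-regular with support $\Sigma$. The constants in the following results depend only on $n$, $\Lambda$ and the constants in the hypotheses.

\smallskip
(F1) If $\int_B|\RR_t(\chi_{2B}\sigma)|\,d\sigma\le Kr^n$ for all $t>0$ and all balls $B=B(x,r)$ with $x\in\Sigma$, then $\sigma$ is UR. This is the $T1$ theorem for antisymmetric kernels (see \cite{Ch90}) followed by \cite{NTV14a}.

\smallskip
(F2) If $\sigma$ is UR and $\mu$ has $n$-growth, then $f\mapsto\RR_*(f\mu)$ and $f\mapsto M_n(f\mu)$ are bounded from $L^2(\mu)$ to $L^2(\sigma)$. See \cite{DS91} and \cite[Part III]{Da91}.

\smallskip
(F3) If $\sigma$ is UR, $\delta=\dist(\cdot,\Sigma)$, $a>1$ and $1<p<\infty$, then the square function
\[
\Big(\int_{|y-x|<a\delta(y)}|\nabla^2S_0(g\sigma)(y)|^2\,\delta(y)^{1-n}\,dy\Big)^{1/2}
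\]
has $L^p(\sigma)$ norm $\lesssim\|g\|_{L^p(\sigma)}$. See \cite{DS93} for $p=2$ and \cite{HMMM17} for all $p$.

\smallskip
(F4) Let $\beta_\sigma(x,t)=\inf_L t^{-n-1}\int_{B(x,t)}\dist(y,L)\,d\sigma(y)$, the infimum being over hyperplanes. Then $\sigma$ is UR if and only if
\begin{equation}\label{eq:GL}
\int_{B(x,r)}\int_0^r\beta_\sigma(y,t)^2\,\frac{dt}t\,d\sigma(y)\lesssim r^n\qquad(x\in\Sigma,\ r>0),
\end{equation}
see \cite{DS91}. A compact subset of $\Sigma$ on which $\int_0^1\beta_\sigma(x,t)^2\frac{dt}t<\infty$ a.e.\ is rectifiable \cite{Pa97}.

\smallskip
(F5) Let $\gamma_\sigma(x,t)=t^{-n-1}\inf_{c,L}\sup_\varphi|\int\varphi\,d(\sigma-c\HH^n|_L)|$. Here $c\ge0$, $L$ is a hyperplane meeting $\overline{B(x,t)}$, and $\varphi$ is $1$-Lipschitz and supported in that ball. If $\sigma$ is UR, then \eqref{eq:GL} holds with $\gamma_\sigma$ in place of $\beta_\sigma$. These are the $\alpha$-numbers of Tolsa \cite{To09}.

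\smallskip
We also use the dyadic cubes of an AD-regular measure $\mu$ with support $E$, see \cite{Ch90,Da91}. Given $x\in E$ and $r\le\diam E$, let $E'$ be the union of the cubes of a fixed size $\approx r$ which meet $B(x,r)$. Then $\mu|_{E'}$ is AD-regular with a uniform constant, it agrees with $\mu$ on $B(x,r)$, and $\diam E'\approx r$. We call it the \emph{localization} of $\mu$ to $B(x,r)$.

\section{The Helmholtz projection near a uniformly rectifiable set}\label{sec:helm}

In this section $\sigma$ is a UR measure with unbounded support $\Sigma$, the measure $\mu$ has $n$-growth, and $h$ is a $1$-Lipschitz function on $\Rn$ with
\begin{equation}\label{eq:h}
\inf h>0,\qquad\dist(\cdot,\Sigma)\le3h .
\end{equation}
The implicit constants depend on $n$, $\Lambda$, the UR constants of $\sigma$ and the growth constant of $\mu$. They do not depend on $h$.

For $V\in L^2(\Rn;\Rn)$ let $PV=-\nabla S_0\dv V$. This is the gradient field in $L^2$ which satisfies $\dv(A_0PV)=\dv V$. The operator $P$ is bounded on $L^2(\Rn)$. Its kernel is smooth away from the origin and homogeneous of degree $-n-1$.

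\subsection{Two norms}
Let $\mathcal W$ be the family of maximal half-open dyadic cubes $W\subset\Rn$ with $100\diam W\le\inf_Wh$. It is a partition of $\Rn$. We have $h\approx\ell(W)$ on $50W$, and the cubes $50W$ have bounded overlap. Let $x_W$ be the center of $W$ and put $\Delta_W=\Sigma\cap B(x_W,4h(x_W))$, so that $\sigma(\Delta_W)\approx\ell(W)^n$.

For a sequence $a=(a_W)$ of nonnegative numbers and $x\in\Sigma$, set
\[
Na(x)=\sup_{W:\,x\in\Delta_W}a_W,\qquad\cA a(x)=\Big(\sum_{W:\,x\in\Delta_W}a_W^2\Big)^{1/2}.
\]
Thus $\|\cA a\|_{L^2(\sigma)}^2\approx\sum a_W^2\ell(W)^n$. We write $a^*_W$ for the sum of $a_{W'}$ over the cubes with $10W'\cap10W\ne\varnothing$. Passing from $a$ to $a^*$ amounts to a change of aperture, so it increases the $L^2(\sigma)$ norms of $Na$ and $\cA a$ at most by a constant factor.

A nonnegative sequence $(c_W)$ is \emph{Carleson with constant $C$} if $\sum_{W\subset B(x,t)}c_W\le Ct^n$ for all balls. In that case Carleson's embedding theorem gives
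\begin{equation}\label{eq:emb}
\sum_Wa_W^2\,c_W\lesssim C\,\|Na\|^2_{L^2(\sigma)} .
\end{equation}
For example, $(\mu(W))$ is Carleson. Call $W$ a \emph{bottom cube} if $10W\cap\Sigma\ne\varnothing$. For these cubes $\sigma(20W)\approx\ell(W)^n$, so the sequence equal to $\ell(W)^n$ on bottom cubes and to $0$ elsewhere is Carleson too.

For a vector or matrix field $V$ let
\[
m_W(V)=\Big(\fint_{3W}|V|^2\Big)^{1/2},\qquad o_W(V)=m_W\Big(V-\fint_{3W}V\Big),
\]
and define
\[
\|V\|_X=\|Nm(V)\|_{L^2(\sigma)}+\|\cA o(V)\|_{L^2(\sigma)},\qquad\|V\|_Y=\|\cA m(V)\|_{L^2(\sigma)} .
\]
Then $\|V\|_X\lesssim\|V\|_Y$ and $\|V\|_Y^2\approx\int|V|^2/h$. Since $\inf h>0$, both norms are finite on $L^2(\Rn)$. Finally, put
\[
\cN_hV(x)=\sup_{t\ge h(x)}\fint_{B(x,t)}|V| .
\]

\begin{lemma}\label{lem:basic}
Let $V\in L^2$.
\begin{enumerate}
\item $\|\cN_hV\|_{L^2(\mu)}\lesssim\|V\|_X$.
\item If $G$ is a matrix field with $|G|\le\ve$ and $(o_W(G)^2\ell(W)^n)$ is Carleson with constant $\ve^2$, then $\|GV\|_X\lesssim\ve\|V\|_X$.
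\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ and $t\gtrsim h(x)$. A cube $W$ which meets $B(x,t)$ has $\ell(W)\lesssim t$ and $\Delta_W\subset B(x,Ct)$. Also $\int_W|V|\lesssim\ell(W)\int_{\Delta_W}Nm(V)\,d\sigma$. For cubes of a fixed size, the sets $\Delta_W$ have bounded overlap. Summing over $W$, we get
\begin{equation}\label{eq:ball}
\fint_{B(x,t)}|V|\lesssim M_\sigma(Nm(V))(x).
\end{equation}
Hence $\sup_W\cN_hV\lesssim\inf_{\Delta_W}M_\sigma(Nm(V))$, and (1) follows from \eqref{eq:emb} with $c_W=\mu(W)$. For (2), use \eqref{eq:emb} and the bound $o_W(GV)\lesssim\ve\,o_W(V)+o_W(G)\,m_W(V)$.
\end{proof}

\subsection{Square summable fields and potentials}

\begin{lemma}\label{lem:YX}
For $\Theta\in L^2$ we have $\|P\Theta\|_X\lesssim\|\Theta\|_Y$.
\end{lemma}

\begin{proof}
Split $\Theta$ into its parts inside and outside $5W$. The $L^2$ bound for $P$, the smoothness of its kernel and the Cauchy--Schwarz inequality give
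\[
o_W(P\Theta)^2\lesssim m_W^*(\Theta)^2+\ell(W)\int_{(5W)^c}\frac{|\Theta(y)|^2}{|y-x_W|^{n+2}}\,dy .
\]
If $y\notin5W$, then $\dist(y,W)\gtrsim h(y)$. So the sum of $|W|\,|y-x_W|^{-n-2}$ over such cubes is $\lesssim1/h(y)$. It follows that $\|\cA o(P\Theta)\|_{L^2(\sigma)}\lesssim\|\Theta\|_Y$.

To estimate $Nm(P\Theta)$, suppose first that $\Theta$ is supported on the bottom cubes. Let $x\in\Delta_W$, $z\in3W$ and $y\in W'\setminus5W$. Then $|z-y|\gtrsim\ell(W')+|x-x_{W'}|$. Thus
\[
Nm(P\Theta)(x)\lesssim Nm^*(\Theta)(x)+\sum_{W'\text{ bottom}}\frac{m_{W'}(\Theta)\,\ell(W')^{n+1}}{(\ell(W')+|x-x_{W'}|)^{n+1}} .
\]
The integral of the last sum against $0\le g\in L^2(\sigma)$ is at most a constant times
\[
\sum_{W'\text{ bottom}}m_{W'}(\Theta)\int_{20W'}M_\sigma g\,d\sigma\lesssim\|\Theta\|_Y\|g\|_{L^2(\sigma)} .
\]

Suppose now that $\Theta$ vanishes on the bottom cubes. Then $P\Theta$ is smooth near $\Sigma$, and $h\approx\dist(\cdot,\Sigma)$ on $5W$ for every cube $W$ on which $\Theta\neq0$. By Fubini's theorem, for bounded $g$ with compact support,
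\[
\Big|\int g\,P\Theta\,d\sigma\Big|\lesssim\int|\Theta|\,|\nabla^2S_0(g\sigma)|\,dy .
\]
Apply Cauchy--Schwarz in each cone, then H\"older's inequality on $\Sigma$, and then (F3). By duality,
\begin{equation}\label{eq:tracep}
\|P\Theta\|_{L^p(\sigma)}\lesssim\|\cA m(\Theta)\|_{L^p(\sigma)},\qquad1<p<\infty .
\end{equation}

We finish with Cotlar's argument. Write $F=\cA m^*(\Theta)$. Given $x\in\Delta_W$, take $B=B(x,t)\supset5W$ with $t\approx\ell(W)$, and put $\Theta_1=\chi_{2B}\Theta$ and $\Theta_2=\Theta-\Theta_1$. By \eqref{eq:ball},
\[
m_W(P\Theta_1)+\operatorname*{osc}_BP\Theta_2\lesssim m_W^*(\Theta)+\sum_{k\ge1}2^{-k}\fint_{2^kB}|\Theta|\lesssim F(x)+M_\sigma F(x).
\]
The function $\cA m(\Theta_1)$ is supported in $CB$. So \eqref{eq:tracep} with $p=3/2$ gives
\[
\fint_B|P\Theta_2|\,d\sigma\le\fint_B|P\Theta|\,d\sigma+\fint_B|P\Theta_1|\,d\sigma\lesssim M_\sigma(P\Theta)(x)+M_\sigma(F^{3/2})(x)^{2/3}.
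\]
Therefore $Nm(P\Theta)\lesssim M_\sigma(P\Theta)+M_\sigma(F^{3/2})^{2/3}$ a.e. Now apply \eqref{eq:tracep} with $p=2$.
\end{proof}

\begin{lemma}\label{lem:source}
If $f\in L^2(\mu)$ has compact support, then $\|\nabla S_0(f\mu)\|_X\lesssim\|f\|_{L^2(\mu)}$.
\end{lemma}

\begin{proof}
Let $\tilde\mu=\sum_W\frac{\mu(W)}{|W|}\chi_W\,dx$, which again has $n$-growth. Let $\tilde f$ be equal on each $W$ to the $\mu$-average of $f$ over $W$, so that $\|\tilde f\|_{L^2(\tilde\mu)}\le\|f\|_{L^2(\mu)}$. By \eqref{eq:trace} and the Riesz representation theorem on each cube,
\[
f\mu-\tilde f\tilde\mu=\dv\Theta,\qquad\text{with}\quad\int_W|\Theta|^2\lesssim\ell(W)\int_W|f|^2d\mu .
\]
Thus $\|\Theta\|_Y\lesssim\|f\|_{L^2(\mu)}$. By Lemma \ref{lem:YX}, it is enough to estimate $V=\nabla S_0(\tilde f\tilde\mu)$.

For $x\in\Delta_W$ we have $m_W(V)\lesssim\RR_*(\tilde f\tilde\mu)(x)+M_n(\tilde f\tilde\mu)(x)$, because the density of $\tilde f\tilde\mu$ is constant on each cube. So (F2) bounds $Nm(V)$.

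By Poincar\'e's inequality, $\|\cA o(V)\|^2_{L^2(\sigma)}\lesssim\int|\nabla V|^2h$. For a test field $\Theta'$ we have
\[
\Big|\int\partial_jV\cdot\Theta'\Big|\le\int|\tilde f|\,|P\Theta'|\,d\tilde\mu\lesssim\|f\|_{L^2(\mu)}\Big(\sum_Wm_W(P\Theta')^2\mu(W)\Big)^{1/2}.
\]
By \eqref{eq:emb} and Lemma \ref{lem:YX}, the last factor is $\lesssim\|\Theta'\|_Y$. By duality, $\int|\nabla V|^2h\lesssim\|f\|^2_{L^2(\mu)}$.
\end{proof}

\subsection{An approximate Helmholtz decomposition}
We need a smooth substitute for the distance to $\Sigma$. Compare the regularized distances of \cite{DEM21}.

\begin{lemma}\label{lem:D}
There are $D\in C^\infty(\Rn)$ and numbers $0\le b_W\lesssim1$ such that $(b_W^2\ell(W)^n)$ is Carleson and, on each $W$,
\[
|D|\lesssim h,\qquad\big||\nabla D|^2-1\big|+h\,|\nabla^2D|\lesssim b_W .
\]
\end{lemma}

\begin{proof}
Choose $y_W\in\Delta_W$ and put $\gamma_W=\gamma_\sigma(y_W,C\ell(W))$, with $C$ a large dimensional constant. Let $c_W$ and $L_W$ be minimizers in the definition of $\gamma_W$. Let $\lambda_W$ be an affine function vanishing on $L_W$, with $|\nabla\lambda_W|=1$ and $\lambda_W(x_W)\ge0$. Take a smooth partition of unity $(\varphi_W)$ with $\supp\varphi_W\subset2W$ and $|\nabla^k\varphi_W|\lesssim\ell(W)^{-k}$. Set
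\[
D=\sum_W\varphi_W\lambda_W .
\]
Let $b_W=1$ for bottom cubes and $b_W=\gamma_W^*$ for the others. The Carleson condition follows from (F5). We always have $|D|\lesssim h$, $|\nabla D|\lesssim1$ and $|\nabla^2D|\lesssim1/h$. So we may assume that $b_W$ is small, and in particular that $10W\cap\Sigma=\varnothing$.

Let $2W'$ meet $W$, so that $x_{W'}\in9W$. We test the definition of $\gamma_{W'}$ three times. A bump function $\varphi$ of width $\ell(W)$ centered at $y_W$ shows that $c_{W'}\gtrsim1$ and that $L_{W'}$ passes near $y_W$. A bump function adapted to $10W$ shows that $L_{W'}$ misses $9W$. Hence $\lambda_{W'}\gtrsim\ell(W)$ on $W$. Finally, using $\varphi\dist(\cdot,L_W)$ for both $\gamma_W$ and $\gamma_{W'}$, we find
\[
\int_{L_{W'}}\varphi\,\dist(\cdot,L_W)\,d\HH^n\lesssim b_W\,\ell(W)^{n+1}.
\]
So the two planes are within $Cb_W\ell(W)$ of each other at this scale. Since $\lambda_W$ and $\lambda_{W'}$ are both $\gtrsim\ell(W)$ on $W$, we obtain there
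\[
|\lambda_{W'}-\lambda_W|+\ell(W)|\nabla\lambda_{W'}-\nabla\lambda_W|\lesssim b_W\ell(W).
\]
The lemma follows by differentiating $D-\lambda_W=\sum_{W'}\varphi_{W'}(\lambda_{W'}-\lambda_W)$.
\end{proof}

\begin{proposition}\label{prop:P}
For $V\in L^2$ we have $\|PV\|_X\lesssim\|V\|_X$.
\end{proposition}

\begin{proof}
Call a field $\Theta\in L^2$ an \emph{error} if $\|\Theta\|_Y\lesssim\|V\|_X$. Let $U=\sum_W\varphi_W\fint_{3W}V$, and let $b=\sum b_W\chi_W$. On $W$ we have $|U|\lesssim m^*_W(V)$ and $h|\nabla U|\lesssim o^*_W(V)$. Also $\fint_W|V-U|^2\lesssim o^*_W(V)^2$. Hence $V-U$ is an error. By \eqref{eq:emb}, so is every field bounded by a constant times $b|U|+h|\nabla U|$.

Put $\nu=\nabla D$ and $a(\nu)=\langle A_0\nu,\nu\rangle+(1-|\nu|^2)^2$, so that $a(\nu)\approx1$. Define
\[
\phi=\frac{\nu\cdot U}{a(\nu)},\qquad U'=U-\phi A_0\nu,\qquad Z_i=\sum_j\partial_j\big(D\,(\nu_jU'_i-\nu_iU'_j)\big).
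\]
By antisymmetry, $\dv Z=0$. By Lemma \ref{lem:D}, $|\nu\cdot U'|\lesssim b|U|$. When we expand $\nabla(D\phi)$ and $Z$, every term in which the derivative does not fall on the factor $D$ is an error. Thus, modulo errors,
\[
\nabla(D\phi)\equiv\phi\nu,\qquad Z\equiv|\nu|^2U'-(\nu\cdot U')\nu\equiv U' .
\]
It follows that $V=A_0\nabla(D\phi)+Z+\Theta$ for some error $\Theta$. All these fields belong to $L^2$. Therefore
\[
PV=\nabla(D\phi)+P\Theta\equiv\frac{\nu\otimes\nu}{a(\nu)}\,V+P\Theta .
\]
The first term on the right is controlled by Lemmas \ref{lem:basic}(2) and \ref{lem:D}, and the second by Lemma \ref{lem:YX}.
\end{proof}

\section{The Main Lemma}\label{sec:main}

Let $\mu$ be AD-regular with compact support $E$. Let $h\ge0$ be a function defined at least on $E$, and let $B=B(x_0,r)$ with $x_0\in E$. We say that $A$ is \emph{$\ve$-flat on $(B,h)$} if $|A-A_0|\le\ve$ on $20B$ and
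\begin{equation}\label{eq:flat}
\int_{B(x,t)}\int_{h(y)}^t\alpha_A(y,s)^2\,\frac{ds}s\,d\mu(y)\le\ve^2t^n\qquad(x\in E\cap2B,\ 0<t\le r).
\end{equation}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $\sigma$ and $h$ be as in Section \ref{sec:helm}. Assume that $h\ge\dist(\cdot,E)$ and $h(x_0)\le r\le\diam E$. There is $\ve>0$, depending only on $n$, $\Lambda$, the AD-regularity constant of $\mu$ and the UR constants of $\sigma$, with the following property. If $A$ is $\ve$-flat on $(B,h)$ and $u\in W^{1,2}(10B)$ solves $L_Au=f\mu$ in $10B$, then
\begin{multline*}
\int_B\ \sup_{h(y)\le s\le2r}\Big(\fint_{B(y,s)}\big|\nabla u-\nabla S_0(f\chi_{10B}\mu)\big|\Big)^2d\mu(y)\\
\le C_0\Big(\int_{10B}|f|^2d\mu+\frac1r\int_{10B}|\nabla u|^2\Big).
\end{multline*}
The constant $C_0$ depends only on $n$, $\Lambda$ and the AD-regularity constant of $\mu$.
\end{lemma}

It will be essential that $C_0$ does not depend on $\sigma$.

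\begin{proof}
We write $C_\sigma$ for constants which may depend on the UR constants of $\sigma$. The other constants do not. We use the cubes and the norms of Section \ref{sec:helm} for the function $h'=\max(h,\dist(\cdot,B))$, which equals $h$ on $B$.

Let $\psi$ be a standard cutoff function, equal to $1$ on $10B$ and supported in $11B$. Put $G=\psi(A-A_0)$ and $A'=A_0+G$. Only cubes with $\ell(W)\lesssim r$ can have $o_W(G)\ne0$. For a small constant $c$, boundedly many of them have $\ell(W)\ge cr$, and for those $o_W(G)\lesssim\ve$. The others lie close to $B$ and satisfy
\[
o_W(G)\lesssim o_W(A)+\ve\,\ell(W)/r .
\]
For each of these pick $y\in E$ with $|y-x_W|\lesssim\ell(W)$. If $z\in E\cap B(y,\ell(W))$ and $C\ell(W)\le s\le2C\ell(W)$, then $h(z)\le s$ and $o_W(A)\lesssim\alpha_A(z,s)$. These sets of pairs $(z,s)$ have bounded overlap. So \eqref{eq:flat} shows that $(o_W(G)^2\ell(W)^n)$ is Carleson with constant $C_\sigma\ve^2$.

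By Lemma \ref{lem:basic}(2) and Proposition \ref{prop:P}, $\|P(GV)\|_X\le C_\sigma\ve\|V\|_X$. Since $\|V\|_X$ is finite for $V\in L^2$, we can absorb this term when $\ve$ is small. Together with Lemma \ref{lem:basic}(1), this gives, for $V,V_0\in L^2$,
\begin{equation}\label{eq:absorb}
V=V_0-P(GV)\quad\Longrightarrow\quad\|\cN_{h'}(V-V_0)\|_{L^2(\mu)}\le C_\sigma\ve\|V_0\|_X .
\end{equation}

Let $g=f\chi_{10B}$. We apply \eqref{eq:absorb} to $V=\nabla S_{A'}(g\mu)$ and $V_0=\nabla S_0(g\mu)$. By Lemma \ref{lem:source},
\begin{equation}\label{eq:first}
\big\|\cN_{h'}\big(\nabla S_{A'}(g\mu)-\nabla S_0(g\mu)\big)\big\|_{L^2(\mu)}\le C_\sigma\ve\|g\|_{L^2(\mu)} .
\end{equation}

It remains to estimate $w=u-S_{A'}(g\mu)$, which solves $L_{A'}w=0$ in $10B$. By \eqref{eq:energy},
\[
\mathcal E:=\frac1r\int_{10B}|\nabla w|^2\lesssim\frac1r\int_{10B}|\nabla u|^2+\|g\|_{L^2(\mu)}^2 .
\]
Normalize $w$ to have mean zero on the annulus $\Omega=7B\setminus4B$. Let $\eta$ be a cutoff function equal to $1$ on $5B$ and supported in $6B$. For smooth $\varphi$,
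\[
\int A'\nabla(\eta w)\cdot\nabla\varphi=\int_\Omega\big(wA'\nabla\eta\cdot\nabla\varphi-\varphi\,A'\nabla w\cdot\nabla\eta\big).
\]
This expression vanishes for constant $\varphi$. By Poincar\'e's inequality it is therefore $\lesssim(r\mathcal E)^{1/2}\|\nabla\varphi\|_{L^2(\Omega)}$. Hence $\dv(A'\nabla(\eta w))=\dv\Theta$ for a field $\Theta$ supported in $\Omega$ with $\|\Theta\|_2^2\lesssim r\mathcal E$. In other words,
\[
\nabla(\eta w)=P\Theta-P(G\nabla(\eta w)).
\]
Since $h'\ge r$ on $\Omega$, Lemma \ref{lem:YX} and \eqref{eq:absorb} give
\[
\|\cN_{h'}(\nabla(\eta w)-P\Theta)\|_{L^2(\mu)}\le C_\sigma\ve\,\mathcal E^{1/2}.
\]
On $3B$ we have $\nabla(\eta w)=\nabla w$, and the size of the kernel of $P$ gives $|P\Theta|^2\lesssim r^{-n}\mathcal E$ there. Combine these bounds with \eqref{eq:first}, and choose $\ve$ so that $C_\sigma\ve\le1$.
\end{proof}

\section{The approximating measures}\label{sec:approx}

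In this section $\mu$ is AD-regular with compact support $E$, and $R=\diam E$. Given a $1$-Lipschitz function $h\colon E\to[0,\infty)$ and $s>0$, put $h_s=\max(h,s)$ and
\[
k(h_s)=\sup_{x\in E,\ r>0}\ \frac1{r^n}\int_{B(x,r)}\big|\RR_{h_s(y)}(\chi_{B(x,2r)}\mu)(y)\big|\,d\mu(y).
\]

\begin{lemma}\label{lem:discs}
Assume that $0<h\le2R$ on $E$ and that $k(h_s)\le K$ for all $s>0$. Then there is a UR measure with unbounded support $\Sigma$ such that $\dist(\cdot,\Sigma)\le h$ on $E$. Moreover,
\begin{equation}\label{eq:beta}
\int_E\int_{h(x)}^R\beta_\mu(x,t)^2\,\frac{dt}t\,d\mu(x)\le CR^n .
\end{equation}
The constant $C$ and the UR constants depend only on $K$, $n$, $\Lambda$ and the AD-regularity constant of $\mu$.
\end{lemma}

\begin{proof}
Choose a maximal family of points $x_i\in E$ such that, with $r_i=h(x_i)$, the balls $B(x_i,r_i/10)$ are disjoint. The balls $B_i=B(x_i,r_i/2)$ cover $E$. Split $E$ into Borel sets $E_i$ with $E\cap B(x_i,r_i/10)\subset E_i\subset B_i$, so that $\mu(E_i)\approx r_i^n$. Let $D_i$ be a flat $n$-dimensional disc with center $x_i$ and radius $r_i/20$. Let $\sigma$ be the measure which spreads the mass $\mu(E_i)$ uniformly over $D_i$, for each $i$.

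Consider a ball $B(z,t)$ with $z\in D_i$. If $t\le r_i/20$, it meets no other disc. If $t\gtrsim r_i$, every $B_j$ which meets it has $r_j\lesssim t$, because $h$ is Lipschitz. If $t\ge10r_i$, it contains $D_j$ whenever $E_j$ meets $B(x_i,t/10)$. It follows that $\sigma$ is AD-regular.

We check (F1) for $\sigma$. Write $i\sim j$ if $\dist(B_i,B_j)<(r_i+r_j)/20$. In that case $r_i\approx r_j$, so each $i$ has boundedly many such neighbors. If $i\not\sim j$, all distances between points of $B_i$ and $B_j$ are comparable to $|x_i-x_j|$.

For a set of indices $J$, let $\sigma_J$ and $\mu_J$ be the restrictions of $\sigma$ and $\mu$ to $\bigcup_JD_j$ and $\bigcup_JE_j$. For $i\in J$, $z\in D_i$, $y\in E_i$ and $s>0$, we claim that
\begin{equation}\label{eq:compare}
|\RR_s\sigma_J(z)-\RR_{h_s(y)}\mu_J(y)|\lesssim1+|\RR_s(\sigma|_{D_i})(z)|+\sum_{j\in J,\ j\not\sim i}\frac{(r_i+r_j)\,r_j^n}{|x_i-x_j|^{n+1}} .
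\end{equation}
Indeed, the set $E_i$ and the neighbors $j\ne i$ contribute $O(1)$. Any other index which is neither entirely kept nor entirely discarded by both truncations has $|x_i-x_j|\approx h_s(y)$. These indices contribute $O(1)$ in total. For the remaining ones we use $\sigma(D_j)=\mu(E_j)$ and the smoothness of the kernel. This proves the claim.

We have $\sum_{j\not\sim i}r_ir_j^n|x_i-x_j|^{-n-1}\lesssim1$ for each $i$, and $\RR_s$ is bounded in $L^2$ of a hyperplane. By the symmetry between $i$ and $j$, the integral of the right side of \eqref{eq:compare} against $\sigma_J$ is therefore $\lesssim\sum_Jr_j^n$.

Now let $B=B(z,t)$ with $z\in D_i$. If $t\le r_i/40$, then $2B$ meets only $D_i$, and the testing condition in (F1) is clear. Otherwise, take $B'=B(x_i,Ct)$ containing all the $B_j$ which meet $2B$, and let $J=\{j:B_j\cap2B'\ne\varnothing\}$. Then $\sum_Jr_j^n\lesssim t^n$. On $B$, replacing $\chi_{2B}\sigma$ by $\sigma_J$ changes the truncated transforms by $O(1)$. The same holds on $B'$ for $\chi_{2B'}\mu$ and $\mu_J$. Averaging \eqref{eq:compare} in $y$ and integrating in $z$, we get
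\[
\int_B|\RR_s(\chi_{2B}\sigma)|\,d\sigma\lesssim(1+K)\,t^n .
\]
So $\sigma$ is UR. Adding to it the surface measure of a hyperplane through $x_1$ gives the measure in the statement.

Finally, if $x\in E_i$, $z\in D_i$ and $t\ge h(x)$, then
\[
\beta_\mu(x,t)\lesssim\beta_\sigma(z,Ct)+\frac1{t^{n+1}}\int_{B(x,t)}h\,d\mu .
\]
The first term is handled by (F4). Since $h\le2t$ on $B(x,t)$, the second contributes to \eqref{eq:beta} at most $C\int h(y)^2\int_{h(y)/2}^\infty t^{-3}\,dt\,d\mu(y)\lesssim R^n$.
\end{proof}

The next criterion involves no a priori assumption of rectifiability.

\begin{proposition}\label{prop:test}
For every $K\ge1$ there are $\ve>0$ and $C$, depending only on $K$, $n$, $\Lambda$ and the AD-regularity constant of $\mu$, with the following property. Let $h\colon E\to[0,\infty)$ be $1$-Lipschitz. Suppose that for every ball $B=B(x,r)$ with $x\in E$ and $h(x)\le r\le R/K$:
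\begin{enumerate}
\item[(i)] $A$ is $\ve$-flat on $(B,h)$, with $A_0$ independent of $B$;
\item[(ii)] there is $u\in W^{1,2}(10B)$ solving $L_Au=f\mu$ in $10B$, for some $f$, such that
\begin{gather*}
\int_{10B}|f-1|^2d\mu\le\ve^2r^n,\qquad\fint_{10B}|\nabla u|^2\le K,\\
\sup_{0<s\le r}\int_B\Big|\fint_{B(y,h_s(y))}\nabla u\Big|\,d\mu(y)\le Kr^n .
\end{gather*}
\end{enumerate}
Then \eqref{eq:beta} holds.
\end{proposition}

\begin{proof}
We may assume that $h\le2R$, since otherwise $h>R$ on all of $E$. We claim that $k(h_s)\le K_1$ for all $s>0$, where $K_1$ is specified below. Given the claim, apply Lemma \ref{lem:discs} to $h_\rho$ and let $\rho\to0$.

The claim is trivial for $s\ge R$. Let $\rho\le R$ and assume the claim for $s\ge2\rho$. By the growth of $\mu$, we then have $k(h_s)\le K_1+C$ for all $s\ge\rho$. So Lemma \ref{lem:discs}, applied to $h_\rho$, gives a UR measure $\sigma$ whose constants are controlled by $K_1$ and do not depend on $\rho$. Extend $h_\rho$ to $\Rn$ by
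\[
h_\rho(z)=\inf_{y\in E}\big(h_\rho(y)+|z-y|\big).
\]
The extension is $1$-Lipschitz, dominates $\dist(\cdot,E)$ and satisfies \eqref{eq:h}.

Let $\rho\le s\le2\rho$, and let $B=B(x,r)$ be a ball in the definition of $k(h_s)$. If $r<h_s(x)$, the integrand is $O(1)$. Suppose that $h_s(x)\le r\le R/K$, and take $u$ and $f$ from (ii). By \eqref{eq:avg}, for $y\in B\cap E$,
\begin{multline*}
|\RR_{h_s(y)}(\chi_{2B}\mu)(y)|\le C+\Big|\fint_{B(y,h_s(y))}\nabla u\Big|\\
+\fint_{B(y,h_s(y))}|\nabla u-\nabla S_0(f\chi_{10B}\mu)|+\cN_{h_\rho}\big(\nabla S_0((f-1)\chi_{10B}\mu)\big)(y).
\end{multline*}
We integrate over $B$. The second term gives at most $Kr^n$. If $\ve$ is small in terms of $K_1$, the Main Lemma bounds the third by $C(K)r^n$, where $C(K)$ \emph{does not depend on $K_1$}. By Lemmas \ref{lem:basic} and \ref{lem:source}, the fourth gives at most $C_\sigma\ve r^n\le r^n$.

A ball with $r>R/K$ is treated by covering $E$ with $C(K)$ balls $B'$ of radius $R/K$. On each $B'$, the mass outside $2B'$ contributes at most $C(K)$ to the integrand.

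Altogether $k(h_s)\le C'(K)$, with $C'(K)$ independent of $K_1$. We take $K_1=C'(K)$ and then choose $\ve$. This closes the induction.
\end{proof}

\section{The proofs of Theorems \ref{thm:DKP} and \ref{thm:pt}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:DKP}(2)]
Let $E=\supp\mu$, and note that $A$ is uniformly continuous near $E$.

Suppose that $\mu$ is UR. Let $\sigma$ be the sum of $\mu$ and the surface measure of a hyperplane meeting $E$, and let $h=\max(\dist(\cdot,E),\rho)$. Fix $r$ so small that, for every $x_0\in E$ and every $\rho\leq r$, the Main Lemma applies to $B(x_0,r)$ with $A_0=A(x_0)$. Apply it to $u=S_A(f\mu)$, and use \eqref{eq:energy} and Lemmas \ref{lem:basic} and \ref{lem:source}. Summing over a finite cover of $E$ and letting $\rho\to0$, we get
\[
\Big\|\sup_{t\le r}|T_{\mu,t}f|\Big\|_{L^2(\mu)}\lesssim\|f\|_{L^2(\mu)} .
\]
The radii $t>r$ are controlled by \eqref{eq:energy}. So $T_{\mu,*}$ is bounded, and hence so is $T_\mu$.

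Suppose that $T_\mu$ is bounded. Let $\mu'$ be the localization of $\mu$ to $B(x_0,2r)$. We apply Proposition \ref{prop:test} to $\mu'$, with $h=0$ and $A_0=A(x_0)$. By \eqref{eq:energy}, condition (ii) holds with $u=S_A(\chi_{10B}\mu')$, $f=1$, and a constant $K$ independent of $x_0$ and $r$. Condition (i) holds when $r$ is small, uniformly in $x_0$. This proves \eqref{eq:GL} for $\mu$ and all small $r$. Since $\beta_\mu\lesssim1$ and $E$ is compact, \eqref{eq:GL} follows for all $r$. By (F4), $\mu$ is UR.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DKP}(1)]
Since $T_{\mu,*}$ is bounded, the functions $u=S_A(\chi_{10B}\mu')$ satisfy condition (ii) of Proposition \ref{prop:test} with a fixed $K$, for every localization $\mu'$ and \emph{every} $h$. Let $\ve$ be given by that proposition, and let $\eta$ be a small multiple of $\ve$.

For a dyadic cube $Q$ of $\mu$, fix $x_Q\in Q$ and put $\alpha(Q)=\alpha_A(x_Q,C\ell(Q))$, with $C$ large. By hypothesis, $\sum_{Q\subset Q_0}\alpha(Q)^2\mu(Q)\lesssim\mu(Q_0)$ for every small cube $Q_0$. By continuity, if $Q_0$ is small enough then $\alpha(Q)^2\le\eta^2/2$ for all $Q\subset Q_0$. Fix such a cube.

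Given a cube $S\subset Q_0$, let $\mathcal T(S)$ consist of the cubes $Q\subset S$ with
\[
\sum_{Q':\,Q\subset Q'\subset S}\alpha(Q')^2\le\eta^2 .
\]
Start with $S=Q_0$, and repeat the construction with each maximal cube $S'\subset S$ outside $\mathcal T(S)$. This splits the subcubes of $Q_0$ into trees. The sum of $\alpha(Q')^2$ over the ancestors of $S'$ in $\mathcal T(S)$ is at least $\eta^2/2$. Hence the top cubes satisfy
\begin{equation}\label{eq:pack}
\sum_S\mu(S)\le\mu(Q_0)+2\eta^{-2}\sum_{Q\subset Q_0}\alpha(Q)^2\mu(Q)\lesssim\mu(Q_0).
\end{equation}

For a top cube $S$, let $\mu'$ be the localization of $\mu$ to $B(x_S,C\ell(S))$, and let $R\approx\ell(S)$ be the diameter of its support. Put
\[
h(y)=\inf_{Q\in\mathcal T(S)}\big(\ell(Q)+\dist(y,Q)\big).
\]
Compare the balls $B(y,s)$, for $s>h(y)$, with the ancestors of a cube which nearly attains this infimum. For the scales $s\approx R$ use the continuity of $A$. We find that $\int_{h(y)}^{R}\alpha_A(y,s)^2\frac{ds}s\lesssim\eta^2$. So condition (i) holds with $A_0=A(x_S)$ if $Q_0$ is small enough. Since $h\le\ell(Q)$ on each $Q\in\mathcal T(S)$, Proposition \ref{prop:test} gives
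\[
\sum_{Q\in\mathcal T(S)}\int_Q\int_{\ell(Q)}^{2\ell(Q)}\beta_\mu(x,t)^2\,\frac{dt}t\,d\mu(x)\lesssim\mu(S).
\]
Summing over $S$ with \eqref{eq:pack}, we obtain \eqref{eq:GL} for small balls, and therefore for all balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pt}]
We first treat the rectifiable part. By Egorov's theorem, it suffices to consider a compact set $F\subset E\cap U$ which lies in a Lipschitz graph $\Sigma$ and on which $\int_0^r\alpha_A(x,t)^2\frac{dt}t\to0$ uniformly. If $\hat y\in F$ is closest to $y$, then
\begin{equation}\label{eq:near}
\alpha_A(y,s)\lesssim\alpha_A(\hat y,2s)\qquad\text{for }s\ge\dist(y,F).
\end{equation}
So the Main Lemma applies with $\sigma=\HH^n|_\Sigma$ and $h=\max(\dist(\cdot,F),\rho)$, on balls centered on $F$ of a small radius independent of $\rho$. Using Lemmas \ref{lem:basic} and \ref{lem:source} and letting $\rho\to0$, we see that the upper limit is finite a.e.\ on $F$.

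For the converse, let $Z$ be the set of points where $f\ne0$, \eqref{eq:pt} holds and the upper limit is finite. We must show that $Z$ is rectifiable. Put $e(x,t)=(\fint_{B(x,t)}|\nabla u|^2)^{1/2}$, and let $x\in Z$ be an $L^2(\mu)$-Lebesgue point of $f$. Let $v$ solve the equation with constant matrix $A(x)$ in $B(x,t)$, with the boundary values of $u$. By \eqref{eq:trace} and the continuity of $A$,
\[
\Big(\fint_{B(x,t)}|\nabla(u-v)|^2\Big)^{1/2}\le o(1)\,e(x,t)+O(1)\qquad(t\to0).
\]
For fixed $0<\tau<1/2$, the oscillation of $\nabla v$ on $B(x,\tau t)$ is at most $C\tau e(x,t)$. Hence
\[
e(x,\tau t)\le\Big|\fint_{B(x,\tau t)}\nabla u\Big|+(C\tau+o(1))\,e(x,t)+O(1).
\]
Taking $\tau$ small and iterating, we get $\limsup_{t\to0}e(x,t)<\infty$.

Fix $K_0\geq1$ and consider the points of $Z$ where $\limsup_{t\to0} e(x,t)<K_0|f(x)|$. Let $K$ be a large multiple of $K_0^2$, let $\ve$ be given by Proposition \ref{prop:test}, and let $\eta$ be a small multiple of $\ve$. By the theorems of Egorov and Lusin, almost all these points are covered by countably many compact sets $F$ of the following kind. There are $c\ne0$, $x_0\in F$ and a small $r>0$ such that $F\subset B(x_0,r/2)$, $B(x_0,2r)\subset U$, $|A-A(x_0)|\le\eta$ on $B(x_0,r)$, and for $x\in F$ and $t\le r$,
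\[
e(x,t)\le2K_0|c|,\qquad\int_{B(x,t)}\Big|\frac fc-1\Big|^2d\mu\le\eta^2t^n,\qquad\int_0^r\alpha_A(x,s)^2\,\frac{ds}s\le\eta^2 .
\]

Apply Proposition \ref{prop:test} to the localization of $\mu$ to $B(x_0,r)$, with $h=\dist(\cdot,F)$. Since $K$ is large, the balls $B$ to be tested satisfy $30B\subset B(x_0,r)$. Condition (i) follows from \eqref{eq:near}. Each of the balls $10B$ and $B(y,h_s(y))$ lies in a ball of comparable radius centered on $F$, so $u/c$ satisfies (ii). Since $h=0$ on $F$, \eqref{eq:beta} and (F4) show that $F$ is rectifiable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let $u$ be Lipschitz in $U$ and solve the equation off $E$, and put $\mu=\HH^n|_E$. A test function $\varphi$ may be multiplied by $(1-\dist(\cdot,E)/t)_+$ without changing $\langle L_Au,\varphi\rangle$. Letting $t\to0$ and using AD-regularity, we get $|\langle L_Au,\varphi\rangle|\lesssim\int|\varphi|\,d\mu$. So $L_Au=f\mu$ with $f$ bounded. By Theorem \ref{thm:pt}, $f=0$ a.e.

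(2) By Pajot's covering theorem (see \cite{Pa97,NTV14b}), $E$ is covered up to a null set by countably many compact AD-regular sets $E_k$. Apply Theorem \ref{thm:pt} to $\HH^n|_{E_k}$, with $f=\chi_{E\cap E_k}$ and $u=S_A(\HH^n|_{E\cap E_k})$. The upper limit is at most $T_{\mu,*}f$, which is finite a.e.\ on $E\cap E_k$.
\end{proof}

\section{The examples and the proof of Theorem \ref{thm:main}}\label{sec:ex}

We use standard facts about a quasiconformal homeomorphism $\Phi$ of $\C$, for which we refer to \cite{AIM09}. The matrix
\[
A_\Phi=\det(D\Phi)\,(D\Phi)^{-1}(D\Phi)^{-T}
\]
is symmetric and uniformly elliptic, and it is a smooth function of the Beltrami coefficient $\bel_\Phi=\Phi_{\bar z}/\Phi_z$. The map $\Phi$ conjugates $L_{A_\Phi}$ to the Laplacian. In particular, $-\frac1{2\pi}\log|\Phi(z)-\Phi(y)|$ is a fundamental solution of $L_{A_\Phi}$.

We write the points of $\Rn$ as $(z,\xi)\in\C\times\R^{n-1}$. In all three examples,
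\begin{equation}\label{eq:prod}
A(z,\xi)=\begin{pmatrix}A_\Phi(z)&0\\0&I_{n-1}\end{pmatrix}.
\end{equation}
In the last two, $E=E_0\times[-1,1]^{n-1}$ for a compact set $E_0\subset\C$ which is AD-regular of dimension one. An AD-regular set has a tangent plane at almost every point of any rectifiable subset. So $E$ is purely unrectifiable if $E_0$ has a tangent line at none of its points.

\subsection{A criterion for boundedness}
The next lemma says that $T_\mu$ is bounded if $E_0$ looks like a curve between consecutive scales $r_j$, and $\Phi$ contracts by a fixed factor from each of these scales to the next.

\begin{lemma}\label{lem:crit}
Let $\mu_0$ be a $1$-dimensional AD-regular measure with compact support $E_0\subset\C$, and let $\Phi$ be quasiconformal. Let $1=r_0>r_1>\cdots$. Let $\cU_0=\{E_0\},\cU_1,\dots$ be nested partitions of $E_0$, where the members of $\cU_j$ have diameter $\approx r_j$ and mutual distances $\gtrsim r_j$. Suppose that there are $\kappa<1$ and numbers $d_U>0$ such that the following hold for $U\in\cU_j$, with uniform constants.
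\begin{enumerate}
\item[(i)] $d_V\lesssim\kappa^{k-j}d_U$ if $V\in\cU_k$ and $V\subset U$.
\item[(ii)] On the $cr_j$-neighborhood of $U$ we have $|\Phi-d_U\Psi_U|\lesssim d_Ur_{j+1}$ for some bilipschitz map $\Psi_U$.
\item[(iii)] $U$ lies within $Cr_{j+1}$ of an AD-regular curve contained in that neighborhood.
\end{enumerate}
Assume also that $\sup_jr_{j+1}/r_j$ is small in terms of these constants. Then, for $A$ as in \eqref{eq:prod} and $\mu=\mu_0\times d\xi|_{[-1,1]^{n-1}}$, the operator $T_\mu$ is bounded on $L^2(\mu)$.
\end{lemma}

Since $\mu\approx\HH^n|_E$, the same conclusion holds for $\HH^n|_E$.

\begin{proof}
Put $d(x,t)=t^{-1}\diam\Phi(B(x,t))$. By quasisymmetry, $d(x,2t)\approx d(x,t)$ and $|\Phi(x)-\Phi(y)|\approx d(x,|x-y|)\,|x-y|$. By (ii), $d(x,t)\approx d_U$ for $x\in U\in\cU_j$ and $r_{j+1}\lesssim t\lesssim r_j$. Hence, by (i),
\begin{equation}\label{eq:dmon}
d(x,s)\lesssim d(x,t)\qquad(x\in E_0,\ s\le t\lesssim1).
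\end{equation}

\emph{Step 1: the Cauchy integral.} Fix a large constant $C_1$ and let
\[
\mathcal K_tf(x)=d(x,t)\int_{|x-y|>C_1t}\frac{f(y)\,d\mu_0(y)}{\Phi(x)-\Phi(y)},\qquad0<t\le1 .
\]
We claim that these operators are uniformly bounded on $L^2(\mu_0)$. Let $r_{k+1}<t\le r_k$. Split the integral according to the last index $j\le k$ for which $x$ and $y$ lie in the same $U\in\cU_j$. For such pairs, $|\Phi(x)-\Phi(y)|\approx d_U|x-y|\gtrsim d_Ur_{j+1}$.

By (ii) and (iii), $d_U^{-1}\Phi(U)$ lies within $Cr_{j+1}$ of an AD-regular curve. To each $V\in\cU_{j+1}$ contained in $U$, assign an arc of this curve of length $\approx r_{j+1}$ near $d_U^{-1}\Phi(V)$. These arcs have bounded overlap. Spread the mass $\int_Vf\,d\mu_0$ uniformly over the arc of $V$. For $x\in V$, the $j$-th piece of the integral, multiplied by $d_U$, is then bounded by the maximal Cauchy integral of the resulting function at any point of the arc of $V$, plus $CM_{\mu_0}(f\chi_U)(x)$. By David's theorem \cite{Da84}, this piece has norm $\lesssim1/d_U$ on $L^2(\mu_0|_U)$. Since $d(x,t)\lesssim\kappa^{k-j}d_U$, we can sum over $j$.

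\emph{Step 2: a planar estimate.} Let $B=B(x_0,\rho)$ with $x_0\in E_0$ and $\rho\le1$. Let $v\in W^{1,2}(4B)$ solve $L_{A_\Phi}v=f\mu_0+g$ in $4B$. We claim that for $t\le\rho$,
\begin{equation}\label{eq:planar}
\int_B\fint_{B(x,t)}|\nabla v|^2\,d\mu_0(x)\lesssim\frac1\rho\int_{4B}|\nabla v|^2+\int_{4B}|f|^2d\mu_0+\rho^3\|g\|^2_{L^\infty(4B)} .
\end{equation}
We may assume that $f$ and $g$ vanish outside $4B$. Let $w$ be the potential of $f\mu_0+g$. For $x\in E_0\cap B$, write $w=w_1+w_2$, where $w_1$ is generated by the mass in $B(x,C_1t)$.

For $z,y\in B(x,C_1t)$, quasisymmetry gives
\[
\Big|\log\frac{|\Phi(z)-\Phi(y)|}{t\,d(x,t)}\Big|\lesssim1+\Big|\log\frac{|z-y|}t\Big| .
\]
So the oscillation of $w_1$ on $B(x,2t)$ is $\lesssim t^{1/2}\|f\chi_{B(x,C_1t)}\|_{L^2(\mu_0)}+t^2\|g\|_\infty$. By Caccioppoli's inequality,
\begin{equation}\label{eq:w1}
\fint_{B(x,t)}|\nabla w_1|^2\lesssim\frac1t\int_{B(x,C_1t)}|f|^2d\mu_0+t^2\|g\|_\infty^2 .
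\end{equation}
For $w_2$ we differentiate the kernel, and we use $\fint_{B(x,t)}|D\Phi|^2\lesssim d(x,t)^2$ together with \eqref{eq:dmon}. This gives
\[
\Big(\fint_{B(x,t)}|\nabla w_2|^2\Big)^{1/2}\lesssim|\mathcal K_tf(x)|+M_{\mu_0}f(x)+\rho\|g\|_\infty .
\]
By Step 1, the left side of \eqref{eq:planar} for $w$ is bounded by the last two terms on the right. So is $\rho^{-1}\int_{4B}|\nabla w|^2$, by \eqref{eq:w1} with $x=x_0$ and $t=4\rho$.

Finally, $v-w=H\circ\Phi$ with $H$ harmonic in $\Phi(4B)$. The interior gradient estimate for $H$ yields
\[
\fint_{B(x,t)}|\nabla(v-w)|^2\lesssim\frac{d(x,t)^2}{d(x,\rho)^2}\fint_{4B}|\nabla(v-w)|^2 .
\]
By \eqref{eq:dmon}, this proves \eqref{eq:planar}.

\emph{Step 3: the remaining variables.} Let $u=S_A(f\mu)$, and take the Fourier transform in $\xi$. For a.e.\ frequency $\zeta\ne0$, the function $v=\hat u(\cdot,\zeta)\in W^{1,2}(\C)$ solves
\[
L_{A_\Phi}v+|\zeta|^2v=f_\zeta\,\mu_0,\qquad f_\zeta=\hat f(\cdot,\zeta).
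\]
Put $\mathcal E(\zeta)=\int_\C(|\nabla v|^2+|\zeta|^2|v|^2)$. By \eqref{eq:trace} on squares of side $1/|\zeta|$, we have $\|v\|^2_{L^2(\mu_0)}\lesssim\mathcal E(\zeta)/|\zeta|$. Testing the equation with $\bar v$, we get $|\zeta|\mathcal E(\zeta)\lesssim\|f_\zeta\|^2_{L^2(\mu_0)}$. Together with \eqref{eq:energy}, this gives
\begin{equation}\label{eq:Ezeta}
\int(1+|\zeta|)\,\mathcal E(\zeta)\,d\zeta\lesssim\|f\|^2_{L^2(\mu)} .
\end{equation}

Let $\rho=(1+|\zeta|)^{-1}$ and let $B$ be as in Step 2. The functions $|\re v|$ and $|\im v|$ are subsolutions with right side $|f_\zeta|\mu_0$. By local boundedness and the logarithmic bound for the Green function,
\[
\sup_{4B}|v|^2\lesssim\fint_{8B}|v|^2+\rho\int_{8B}|f_\zeta|^2d\mu_0 .
\]
Apply \eqref{eq:planar} with $g=-|\zeta|^2v$, and sum over a cover of $E_0$ by such balls with bounded overlap. For $t\le\rho$ we get
\[
\int\fint_{B(x,t)}\big(|\nabla v|^2+|\zeta|^2|v|^2\big)\,d\mu_0(x)\lesssim\|f_\zeta\|^2_{L^2(\mu_0)}+(1+|\zeta|)\,\mathcal E(\zeta).
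\]
For $t>\rho$ the same bound follows from Fubini's theorem. Integrate in $\zeta$, and use Plancherel's theorem and \eqref{eq:Ezeta}. We obtain $\int\fint_{B(x,t)}|\nabla u|^2\,d\mu(x)\lesssim\|f\|^2_{L^2(\mu)}$ for all $t>0$, which proves the lemma.
\end{proof}

\subsection{Corrugations}
Let $a$ be a bounded, $2\pi$-periodic holomorphic function on $\{|\im z|<1\}$ which is real on $\R$. For small complex $\ve$ set
\[
J(\ve)=\fint_0^{2\pi}e^{i\ve\sin s}ds=1-\frac{\ve^2}4+O(\ve^4),\qquad H(\ve,\zeta)=\int_0^\zeta\Big(\frac{e^{i\ve\sin s}}{J(\ve)}-1\Big)ds .
\]
The function $H$ is $2\pi$-periodic in $\zeta$ and vanishes for $\ve=0$. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, a large integer $q$ and a small $c>0$. For $k\ge1$ put $\ve_k=c\,\theta(q^{-k})$ and
\[
f_k(z)=z+q^{-k}\chi(q^k\im z)\,H(\ve_ka(z),q^kz).
\]
Then $Df_k=I+O(\ve_k)$ and $D^2f_k=O(\ve_kq^k)$. So $f_k$ is a diffeomorphism which preserves the strip $\{|\im z|<2q^{-k}\}$ and is the identity outside it. If $\int_0^1\theta^2\frac{dt}t=\infty$, then $\sum\ve_k^2=\infty$ for every choice of $q$ and $c$.

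\begin{lemma}\label{lem:corr}
Let $\psi=f_l\circ\dots\circ f_m$, where $1\le l\le m$. The following hold, with constants depending only on $a$.
\begin{enumerate}
\item $|\psi(z)-z|\lesssim\ve_lq^{-l}$, and $\psi$ is holomorphic for $|\im z|<q^{-m}$.
\item $|\bel_\psi|\lesssim\ve_l$ and $|\bel_\psi(z)-\bel_\psi(z')|\lesssim c\,\theta(|z-z'|)$.
\item If $j\in[l,m]$ is the largest index with $|\im z|<2q^{-j}$, then
\[
\log|D\psi(z)|=\Big(\frac{a(\re z)^2}4+O(q^{-1}+\ve_l)\Big)\sum_{k=l}^j\ve_k^2+O(\ve_l),
\]
where $|D\psi|$ is the operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. Let $z$ and $j$ be as in (3), and put $z_k=f_{k+1}\circ\dots\circ f_m(z)$. The maps $f_k$ with $k>j$ are the identity near $z$. For $k<j$ we have $|\im z_k|<2q^{-k-1}$, so $f_k$ is holomorphic near $z_k$. Hence $\bel_\psi=\sum_k\bel_{f_k}$. The summands have disjoint supports, size $O(\ve_k)$ and Lipschitz constant $O(\ve_kq^k)$. By concavity, $\theta(q^{-k})\min(1,q^kt)\le\theta(t)$. This gives (2).

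For $k<j$,
\[
\log|f_k'(z_k)|=-\ve_k\im\big(a(z_k)\sin(q^kz_k)\big)+\frac{\ve_k^2}4\re\big(a(z_k)^2\big)+O(\ve_k^4+\ve_kq^{-k}).
\]
The function $a(z)\sin(q^kz)$ is real on $\R$, and $|\im z_k|\lesssim q^{-j}+\ve_kq^{-k-1}$ by (1). So the first term is $O(\ve_kq^{k-j}+\ve_k^2/q)$. Also $a(z_k)=a(\re z)+O(1/q)$ and $\log|Df_j|=O(\ve_l)$. Summing over $k$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}(1)]
Take $a=1$, $q$ large and $c$ small. The maps $\Phi_k=f_1\circ\dots\circ f_k$ are uniformly quasiconformal, and they stabilize off $\R$. So they converge locally uniformly to a quasiconformal map $\Phi$. Its dilatation is close to $1$, so $\Phi$ is locally H\"older continuous with exponent $3/4$. By Lemma \ref{lem:corr}, the matrix \eqref{eq:prod} belongs to $C^\theta$, we have $\det D\Phi\gtrsim1$ a.e., and $|\Phi_k'|\to\infty$ uniformly on $\R$.

Let $\Pi=\{\im z=0\}$, let $Q_0$ be the unit cube of $\Pi$ centered at the origin, and put $u=S_A(\HH^n|_{Q_0})$. In the region $\re z>2$, write $u(z,\xi)=v(\Phi(z),\xi)$. All the $\xi$-derivatives of $u$ are solutions there, so they are continuous. For fixed $\xi$,
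\[
-\Delta v(\cdot,\xi)=\big(\Delta_\xi u/\det D\Phi\big)\circ\Phi^{-1}
\]
is locally bounded. Thus $v(\cdot,\xi)$ is locally $C^{1,1/2}$, locally uniformly in $\xi$. It follows that $v$ is $C^1$. Write $\nabla'v$ for its gradient in the first variable.

Suppose that $\nabla'v(\Phi(x),0)=0$ for all real $x>2$. Then, locally, $|u(x,0)-u(x',0)|\lesssim|x-x'|^{9/8}$, so $u$ is constant on this ray. This is impossible, because $u>0$ and $u\to0$ at infinity. Hence there is a small disc $\Delta\subset\Pi$ on which $|\nabla'v(\Phi(x),\xi)|\ge c_1>0$.

Fix a small $\tau>0$, and let $t=\tau q^{-k}$ and $(x,\xi)\in\Delta$. By Lemma \ref{lem:corr}(1), $\Phi(z)=\Phi_k(z+o(t))$ as $k\to\infty$, and $\Phi_k$ is univalent in $B(x,q^{-k})$. By Koebe's theorem, for $|z-x|\le t$,
\[
\Phi(z)-\Phi(x)=\Phi_k'(x)\big(z-x+O(\tau t)+o(t)\big).
\]
So on $B((x,\xi),t)$ the function $u$ differs from an affine function of slope at least $c_1|\Phi_k'(x)|$ by at most $(C\tau+o(1))|\Phi_k'(x)|\,t$. By the divergence theorem, if $\tau$ is small and $k$ is large, the average of $\nabla u$ over this ball has length at least $c_1|\Phi_k'(x)|/2$. This tends to infinity uniformly on $\Delta$. We may take for $E$ any cube of $\Pi$ containing $Q_0\cup\Delta$.
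\end{proof}

\subsection{A Cantor set for continuous coefficients}
Assume that $\int_0^1\theta^2\frac{dt}t=\infty$, and let $\mathbb T$ be the unit circle.

\begin{lemma}\label{lem:block}
For every $\eta>0$ there is a smooth diffeomorphism $\tau$ of $\C$, bilipschitz with an absolute constant, such that:
\begin{enumerate}
\item $|\tau(w)-w|<\eta$ for all $w$, and $\tau(w)=w$ if $\dist(w,\mathbb T)\ge\eta$;
\item $|\bel_\tau|\le\eta$ and $|\bel_\tau(w)-\bel_\tau(w')|\le\eta\,\theta(|w-w'|)$;
\item near the curve $\tau^{-1}(\mathbb T)$, the map $\tau$ is holomorphic and $\big||\tau'(w)|\,|10+w|-1\big|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be the principal square root of $\frac12\log\big((10+e^{iz})(10+e^{-iz})\big)$. Then $a(x)^2=\log|10+e^{ix}|$ for real $x$. Take $q$ large, $c$ small and $l$ large, and choose $m$ with $4\le\sum_{k=l}^m\ve_k^2\le4+\ve_l^2$. By Lemma \ref{lem:corr}, $\psi=f_l\circ\dots\circ f_m$ is bilipschitz with an absolute constant, and $|\psi'(x)|$ is as close as we wish to $|10+e^{ix}|$ on $\R$.

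We have $\bel_{\psi^{-1}}\circ\psi=-\bel_\psi\,\psi_z/\overline{\psi_z}$. Near the support of $\bel_{f_k}$, the map $\psi$ is the composition of $f_k$ with a map which is univalent in $\{|\im z|<q^{1-k}\}$. By Koebe's theorem, the gradient of $\psi_z/\overline{\psi_z}$ is $O(q^k)$ there. So the proof of Lemma \ref{lem:corr}(2) applies to $\psi^{-1}$ as well.

The map $\psi$ commutes with translation by $2\pi$ and is the identity outside a thin strip. We may therefore define $\tau$ by $\tau(e^{iz})=e^{i\psi^{-1}(z)}$ and $\tau(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}(2)]
\emph{The set.} We choose inductively small numbers $\eta_j\le2^{-j-10}$, maps $\tau_j$ given by Lemma \ref{lem:block} with $\eta=\eta_j$, and large integers $p_j$, in this order. Put
\[
g_j(w)=10\,(\tau_j(w)^{p_j}-1),\qquad F_j=g_j\circ\dots\circ g_1,\qquad r_j=(p_1\cdots p_j)^{-1},
\]
with $F_0(z)=z$ and $r_0=1$. Define
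\[
E_0=\{z:|F_j(z)|\le2\text{ for all }j\}.
\]

The set $g_j^{-1}(B(0,5))$ has $p_j$ components. They have diameter $\approx1/p_j$ and surround the preimages under $\tau_j$ of the $p_j$-th roots of unity. If $p_j$ is large, they lie in $B(0,2)$ and in the neighborhood from Lemma \ref{lem:block}(3). Then $g_j$ maps each of them conformally onto $B(0,5)$, with
\[
|g_j'(w)|=p_j\,|10+g_j(w)|\,\frac{|\tau_j'(w)|}{|\tau_j(w)|}=(1+O(\eta_j))\,p_j\,\frac{|10+g_j(w)|}{|10+w|}.
\]
Call the components of $F_j^{-1}(B(0,5))$ the \emph{$j$-cells}. The map $F_j$ sends each of them conformally onto $B(0,5)$. The product of the above derivatives telescopes, so
\begin{equation}\label{eq:Fj}
|F_j'|\approx1/r_j\qquad\text{on the }j\text{-cells}.
\end{equation}

Let $\cU_j$ consist of the intersections of $E_0$ with the $j$-cells. On a given cell, write $F_j^{-1}$ for the corresponding inverse branch. By Koebe's theorem, $r_j^{-1}F_j^{-1}$ is uniformly bilipschitz on $B(0,4)$. Hence each $U\in\cU_j$ is at distance $\gtrsim r_j$ from the complement of $F_j^{-1}(B(0,4))$. Its $p_{j+1}$ subcells are evenly distributed along the curve
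\[
\gamma_U=F_j^{-1}(\tau_{j+1}^{-1}(\mathbb T)),
\]
which is a uniformly bilipschitz image of a circle of radius $r_j$. It follows that the measure $\mu_0$ giving mass $r_j$ to each $U\in\cU_j$ is AD-regular. The Hausdorff distance between $U$ and $\gamma_U$ is $O(r_{j+1})$, and $\gamma_U$ surrounds a disc of radius $\approx r_j$. So $E_0$ has no tangent line at any point, and $E$ is purely unrectifiable.

\emph{The coefficients.} Let $\tilde\tau_j=F_{j-1}^{-1}\circ\tau_j\circ F_{j-1}$ on each $(j-1)$-cell, and let $\tilde\tau_j$ be the identity elsewhere. This diffeomorphism preserves each $(j-1)$-cell. It is conformal on the $j$-cells, and there $|\tilde\tau_j'|\le1/2$, by Lemma \ref{lem:block} and Koebe's theorem. Put $\Phi_j=\tilde\tau_1\circ\dots\circ\tilde\tau_j$. By induction, $\Phi_j$ is conformal on the $j$-cells, $F_j$ is a polynomial in $\Phi_j$, and $\bel_{\Phi_j}=\sum_{i\le j}\bel_{\tilde\tau_i}$, where the summands have disjoint supports. We have
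\[
\bel_{\tilde\tau_j}=(\bel_{\tau_j}\circ F_{j-1})\,\overline{F_{j-1}'}/F_{j-1}' .
\]
Since $\eta_j$ is chosen after $F_{j-1}$, we can arrange that $|\bel_{\tilde\tau_j}(z)-\bel_{\tilde\tau_j}(z')|\le2^{-j}\theta(|z-z'|)$. The maps $\Phi_j$ are uniformly quasiconformal and stabilize off $E_0$. They converge to a quasiconformal map $\Phi$ with $\bel_\Phi=\sum_j\bel_{\tilde\tau_j}$. So the matrix \eqref{eq:prod} belongs to $C^\theta$.

\emph{Boundedness.} For $U\in\cU_j$ let $d_U=|\Phi_j'(F_j^{-1}(0))|$. By Koebe's theorem, $d_U^{-1}\Phi_j$ is uniformly bilipschitz on $F_j^{-1}(B(0,4))$. The chain rule and the bound $|\tilde\tau_i'|\le1/2$ give condition (i) of Lemma \ref{lem:crit}, with $\kappa=1/2$. The map $\Phi_{j+1}^{-1}\circ\Phi$ preserves each $(j+1)$-cell and fixes all other points. So (ii) holds with $\Psi_U=d_U^{-1}\Phi_j\circ\tilde\tau_{j+1}$. Condition (iii) holds with the curve $\gamma_U$. Thus $T_\mu$ is bounded.

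\emph{A Lipschitz solution.} For $|w|\ge3/2$ we have $\tau_j(w)=w$ and $|w|^{p_j}\le|g_j(w)|\le20|w|^{p_j}$. Hence the limits
\[
G_j(w)=\lim_{k\to\infty}\frac{r_k}{r_j}\log|g_k\circ\dots\circ g_{j+1}(w)|
\]
exist, are harmonic for $|w|>3/2$, and satisfy $0\le G_j(w)-\log|w|\le C$. In particular, $|\nabla G_j(w)|\lesssim1/|w|$ for $|w|\ge2$.

Define $u=0$ on $E_0$ and $u=r_jG_j\circ F_j$ on $\{|F_j|>2\}$. These definitions are consistent. On $\{|F_j|>2\}$ we have $\Phi=\Phi_j$, so $u$ is a harmonic function of $\Phi$ there. Thus $u$ is a positive solution of $L_{A_\Phi}u=0$ in $\C\setminus E_0$. Since $|g_k(w)|\le20\max(|w|,2)^{p_k}$, we have $u\lesssim r_j$ on the $j$-cells. So $u$ is continuous.

Let $z\notin E_0$, and let $j$ be the first index with $|F_j(z)|>2$. If $j=0$, then $|\nabla u(z)|\lesssim1$. Otherwise, put $w=F_{j-1}(z)$. By \eqref{eq:Fj},
\[
|\nabla u(z)|\lesssim\frac{r_j}{r_{j-1}}\,\frac{|Dg_j(w)|}{|g_j(w)|}\lesssim\frac{|\tau_j(w)|^{p_j-1}}{|g_j(w)|}\lesssim1 .
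\]
So $u$ is Lipschitz. Regard it as a function on $\C\times(-1,1)^{n-1}$. It solves $L_Au=0$ off $E$. It is not a solution across $E$, by Harnack's inequality. Hence $E$ is not removable.

\emph{Elliptic measure.} The set $\Omega=(B(0,10)\setminus E_0)\times(-2,2)^{n-1}$ is a bounded domain, since $E_0$ is totally disconnected. Let $\omega$ and $G$ be its elliptic measure and Green function for some pole, with $G$ extended by zero. Away from the pole, $\dv(A\nabla G)=\omega$. By the maximum principle, $G\lesssim u\lesssim\dist(z,E_0)$ outside a small ball around the pole. Caccioppoli's inequality then gives $\omega(B(x,t))\lesssim t^n$ for $x\in E$ and small $t$. So $\omega|_E\ll\HH^n|_E$. If $\omega(E)=0$, then $G$ would be a nonnegative solution near the points of $E_0\times\{0\}$ and would vanish at those points. This contradicts Harnack's inequality.
\end{proof}

\subsection{A Cantor set for slowly varying coefficients}

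\begin{proof}[Proof of Theorem \ref{thm:ex}(3)]
We compress the plane alternately in the two coordinate directions. Two successive compressions make a conformal contraction.

Since $\int_0^1\theta\frac{dt}t=\infty$, for every small $\eta>0$ there is an even function $g\in C^\infty(\R;[0,1])$ which vanishes for $|t|\ge\eta$, equals $1$ near $0$, and satisfies
\[
|tg'(t)|+|t^2g''(t)|\lesssim\theta(|t|).
\]
Indeed, compose a fixed smooth step function with $\int_{|t|}^\eta\tilde\theta(s)\frac{ds}s$, where $\tilde\theta\approx\theta$ is smooth and $|s\tilde\theta'|\lesssim\theta$. Fix also $\chi\in C_c^\infty((-\frac12,\frac12);[0,1])$ equal to $1$ on $[-\frac14,\frac14]$.

We construct segments of length $r_j$, horizontal for even $j$ and vertical for odd $j$, starting from one segment of length $r_0=1$. Given the $j$-segments, choose $\eta_j\ll r_j$ so small that $\theta(\eta_j)$ is small and $\theta(t)/t\ge1/r_j$ for $t\le\eta_j$. This is possible because $\theta(t)/t\to\infty$ as $t\to0$. Let $g_j$ be as above with $\eta=\eta_j$.

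For a $j$-segment $S$, let $(s,t)$ be the coordinates along and across $S$, with origin at its center. On the \emph{box} $\{|s|\le r_j/2,\ |t|\le\eta_j\}$ define
\[
\tau_j(s,t)=\Big(s,\ t-\tfrac12\chi(s/r_j)\,g_j(t)\,t\Big),
\]
and let $\tau_j$ be the identity outside the boxes. Then
\begin{equation}\label{eq:lam}
D\tau_j=\operatorname{diag}\big(1,\,1-\tfrac12\chi(s/r_j)g_j(t)\big)+O(\theta(|t|)),\qquad|D^2\tau_j|\lesssim\frac{\theta(|t|)}{|t|} .
\end{equation}
So $\tau_j$ is a uniformly bilipschitz diffeomorphism which preserves each box. On the \emph{core} $\{|s|\le r_j/4,\ g_j(t)=1\}$ it is the map $(s,t)\mapsto(s,t/2)$.

The children of $S$ are $p_{j+1}$ segments of length $r_{j+1}=r_j/p_{j+1}$. They are perpendicular to $S$, and their centers lie on the middle quarter of $S$, at spacing $r_{j+1}/4$. We take $p_{j+1}$ so large that their $2r_{j+1}$-neighborhoods lie in the core. Let $E_0$ be the set of points which belong to a box of each generation, and let $\cU_j$ consist of its intersections with the $j$-boxes. The measure giving mass $r_j$ to each $U\in\cU_j$ is AD-regular. Since the directions alternate, $E_0$ has no tangent line at any point.

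Put $\Phi_j=\tau_0\circ\dots\circ\tau_j$,  and let $\Phi_{-1}$ be the identity. On the $r_j$-neighborhood of a $j$-box, $\Phi_{j-1}$ is affine. Its linear part is $2^{-j/2}I$ for even $j$ and $2^{-(j-1)/2}\operatorname{diag}(1,\frac12)$ for odd $j$. So the maps $\Phi_j$ are uniformly quasiconformal and converge to a quasiconformal map $\Phi$. Lemma \ref{lem:crit} applies with $d_U=2^{-j/2}$ and $\Psi_U=d_U^{-1}\Phi_j$, the curve being the middle quarter of the segment. Thus $T_\mu$ is bounded.

It remains to estimate the mean oscillation of $A_\Phi$ on a disc $B$ of radius $\rho$. We have $A_\Phi=I+\sum_ja_j$ a.e., where $a_j=A_{\Phi_j}-A_{\Phi_{j-1}}$ is supported in the $j$-boxes. There $a_j$ is a smooth function of $D\tau_j$, which depends only on the parity of $j$ and vanishes at $I$.

Suppose that $\eta_j\le\rho$. By \eqref{eq:lam} and the bound for $g_j'$, we have $|a_j|\lesssim\theta(\eta_j)(1+\log(\eta_j/|t|))$. The total length of the $j$-segments in $2B$ is $\lesssim\rho$. Hence $\fint_B|a_j|^2\lesssim\theta(\rho)^2\eta_j/\rho$. These terms contribute $O(\theta(\rho))$ in total.

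Among the indices with $\eta_j>\rho$, consider the largest $j$ for which $B$ meets a $j$-box, if there is one. The functions $a_i$ with $i<j$ are constant on $B$, since $B$ lies in the cores of the ancestors of this box. So only $a_j$ remains. If $|t|\ge\rho$ on $B$, then $|\nabla a_j|\lesssim\theta(\rho)/\rho$ on $B$, by \eqref{eq:lam} and concavity. Otherwise $|t|\le3\rho$ on $B$. In that case the error term in \eqref{eq:lam} is $O(\theta(\rho))$, the oscillation of $\chi(s/r_j)$ on $B$ is $\lesssim\rho/r_j\le\theta(\rho)$, and
\[
|g_j(t)-g_j(3\rho)|\lesssim\theta(\rho)\log(3\rho/|t|).
\]
In both cases the $L^2$ mean oscillation of $a_j$ on $B$ is $O(\theta(\rho))$. The same bound follows for the matrix \eqref{eq:prod} on balls of $\Rn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $A\in C^\theta$, then $\alpha_A(x,t)\lesssim\theta(t)$. Under (a), it follows that $\mathcal C_{A,\mu}(r)\to0$ and that \eqref{eq:pt} holds everywhere. Then (b) and (c) follow from Theorem \ref{thm:DKP}(2), and (d) follows from Corollary \ref{cor}(1). If (a) fails, then Theorem \ref{thm:ex}(1) disproves (c), and Theorem \ref{thm:ex}(2) disproves (b) and (d).
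\end{proof}

\end{document}
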